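\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Lf}{\mathbb{L}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Calt}{\mathcal{C}_{\text{alt}}}
\newcommand{\Calg}{\mathcal{C}_{\text{alg}}}

\begin{document}
\title{Algebraic knots modulo alternating knots}
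\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the algebraic knots other than the torus knots $T_{2,q}$ are linearly independent in the smooth concordance group modulo alternating knots. After discarding $T_{3,4}$ and $T_{3,5}$, the same holds in the topological category. The proof carries curves of $SL_2(\R)$ representations across a concordance by means of field extensions of odd degree.
\end{abstract}
\maketitle

\section{Introduction}
Among algebraic knots, the links of irreducible plane curve singularities, only the torus knots $T_{2,q}$ are alternating. It is natural to ask whether the two families stay this far apart up to concordance. Let $\Calg$ and $\Calt$ be the subgroups that they generate in the smooth concordance group $\mathcal{C}$. Sums and mirrors of alternating knots are alternating, so every class in $\Calt$ contains an alternating knot.

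The quotient $\mathcal{C}/\Calt$ was studied by Friedl, Livingston and Zentner \cite{FLZ}. Using the upsilon invariant \cite{OSS} they showed that the knots $T_{p,p+1}$ with $p\geq3$ are independent in it, and they asked whether this holds for all $T_{p,q}$ with $3\leq p<q$. Further combinations were obstructed in \cite{Ze,Al}. Aceto and Alfieri \cite{AA} conjectured a positive answer and proved the following.

\begin{thm}[Aceto \& Alfieri]
If a sum or difference of two torus knots is concordant to an alternating knot, then it is slice, or alternating, or of the form $\pm(T_{3,6n+2}\#-T_{3,6n+1})$.
\end{thm}

They also observed that the upsilon invariant settles the case of a sum of algebraic knots with positive coefficients. When both signs occur, the problem for algebraic knots contains Rudolph's question \cite{Ru} of whether they are independent in $\mathcal{C}$ itself. Torus knots are independent \cite{Li}, but some combinations of algebraic knots are algebraically slice \cite{LM}. Families of these were shown not to be slice in \cite{HKL,CKP}.

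In this paper we determine all relations between algebraic and alternating knots.

\begin{thm}\label{smooth}
The algebraic knots other than the $T_{2,q}$ are linearly independent in $\mathcal{C}/\Calt$. In particular, $\Calg\cap\Calt$ is generated by the knots $T_{2,q}$.
\end{thm}

Almost all of this is topological. Call an algebraic knot \textit{simple} if it is $T_{2,q}$, $T_{3,4}$ or $T_{3,5}$, that is, if its singularity is of type ADE.

\begin{thm}\label{top}
Let $K_1,\dots,K_r$ be distinct algebraic knots and $n_1,\dots,n_r$ non-zero integers. If $n_1K_1\#\cdots\#n_rK_r$ is topologically concordant to an alternating knot, then every $K_j$ is simple.
\end{thm}

The case of torus knots in Theorem \ref{smooth} is the conjecture of Aceto and Alfieri. The case of the unknot in Theorem \ref{top}, together with \cite{Li}, answers Rudolph's question. Theorem \ref{top} says more than these two statements. For instance, the algebraically slice knot
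\[(T_{2,3})_{2,13}\ \#\ T_{2,15}\ \#-(T_{2,3})_{2,15}\ \#-T_{2,13}\]
of \cite{HKL} is not topologically concordant to any alternating knot, and neither are its non-zero multiples. The topological obstruction of \cite{FLZ} comes from negative real roots of the Alexander polynomial, so it vanishes on all algebraic knots.

The proof has two main ingredients. The first is that an alternating knot has no non-abelian $SL_2(\R)$ representations with meridional trace near zero (Lemma \ref{convex}), while a non-simple algebraic knot has a curve of them. To carry this curve across a concordance we view it as a single representation into a quaternion algebra over the field $\R(c)$. The second ingredient extends such representations. Its terms are defined in Sections \ref{quat} and \ref{kuranishi}.

\begin{thm}\label{extension}
Let $Y$ be a rational homology sphere and $\rho:\pi_1(Y)\to PG(\R(c))$ a representation with reduction $\chi$. Suppose that $(Y,\chi)$ is semidefinite. Then for every topological homology cobordism $W$ starting at $Y$, the representation $\rho$ extends to $\pi_1(W)\to PG(\Lf)$ for some field extension $\Lf$ of $\R(c)$ of odd degree.
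\end{thm}

Since the degree is odd, the extended curve has a real point over every real value of $c$. This is what lets us pass from the compact group $SU(2)$ to $SL_2(\R)$. Twisted torsion then identifies a pair of cancelling summands.

Gordon \cite{Go} extended representations over ribbon concordances using the degree argument of Gerstenhaber and Rothaus \cite{GR}. For smooth concordances from a torus knot, $SU(2)$ representations were extended with instantons by Daemi and Scaduto \cite{DS} and by Imori \cite{Im}. This use of instantons goes back to \cite{FS}. Our proof of Theorem \ref{extension} combines the argument of \cite{GR} with a finite-dimensional imitation of the fact that instantons of zero energy are flat. The passage between $SU(2)$ and $SL_2(\R)$ at an abelian representation was studied by Frohman and Klassen \cite{FK} and by Dunfield and Rasmussen \cite{DR}.

\section{Algebraic knots and quaternion algebras}
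We write $E_K$ for the exterior of a knot $K$, and $\mu,\lambda$ for its meridian and longitude. Topological concordances are locally flat.

\subsection{Algebraic knots}\label{algknots}
An algebraic knot is an iterated cable $K=K^{(g)}$ with $g\geq1$. Here $K^{(0)}$ is the unknot, $K^{(i)}$ is the $(p_i,q_i)$-cable of $K^{(i-1)}$, and
\begin{equation}\label{ineq}
p_i\geq2\ ,\qquad \gcd(p_i,q_i)=1\ ,\qquad q_1>p_1\ ,\qquad q_{i+1}>p_iq_ip_{i+1}\ .
\end{equation}
See \cite{EN}. Set $P_i=p_{i+1}\cdots p_g$. Then
\[\Delta_K(t)=\prod_{i=1}^g\Delta_{T_{p_i,q_i}}(t^{P_i})=\frac{t-1}{t^{P_0}-1}\ \prod_{i=1}^g\frac{t^{p_iq_iP_i}-1}{t^{q_iP_i}-1}\ ,\]
and by \eqref{ineq} the exponents increase strictly:
\[1<P_0<q_1P_1<p_1q_1P_1<q_2P_2<\dots<p_gq_g\ .\]
In particular, the roots of $\Delta_K$ are non-trivial roots of unity of order at most $p_gq_g$.

\begin{lem}\label{squares}
Let each of $C$ and $C'$ be an algebraic knot or the unknot. If all roots of $\Delta_C\Delta_{C'}$ have even multiplicity, then $C=C'$.
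\end{lem}
\begin{proof}
Assign the empty list of exponents to the unknot. If the two lists differ, let $e$ be the largest number that lies in exactly one of them. Then a primitive $e$-th root of unity has odd multiplicity. So the lists agree, and they determine the $p_i$ and the $q_i$.
\end{proof}

\begin{defi}
Let $K$ be a non-simple algebraic knot. Its marked stage is $v=g$ if $p_g\geq3$, and $v=g-1$ if $p_g=2$. Its type is $(p,q,P)=(p_v,q_v,P_v)$, and its height is $pqP$.
\end{defi}

Thus $p<q$, and either $P=2$, or $P=1$ and $1/p+1/q<1/2$.

The exterior $E_K$ is the union of the solid torus $E_{K^{(0)}}$ and cable spaces $M_1,\dots,M_g$. Let $\mu_i,\lambda_i$ be the meridian and longitude of $K^{(i)}$. The regular fibre
\[h_i=\mu_i^{p_iq_i}\lambda_i=\mu_{i-1}^{q_i}\lambda_{i-1}^{p_i}\]
is central in $\pi_1(M_i)$. This group is generated by $h_i$ and two elements $a_i,b_i$ such that $\mu_i=a_ib_i$, $a_i^{p_i}\in\langle h_i\rangle$, and $b_i,h_i$ generate the group of the inner torus. In $H_1(M_i)$ we have $\mu_{i-1}=p_i\mu_i$ and $\lambda_i=p_i\lambda_{i-1}$. Collapsing $E_{K^{(i-1)}}$ to a solid torus gives a degree one map $E_{K^{(i)}}\to E_{T_{p_i,q_i}}$.

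\subsection{Quaternion algebras}\label{quat}
Let $\K=\R(c)$, and fix $s\in\K$ with a simple zero at a point $c_0\in\R$. For a finite extension $\Lf$ of $\K$, consider the quaternion algebra
\[D_\Lf=\{z+w\bJ\ :\ z,w\in\Lf\otimes_\R\C\}\ ,\qquad \bJ^2=-s\ ,\qquad \bJ z=\bar z\bJ\ ,\]
with norm $z\bar z+sw\bar w$. Let $G(\Lf)$ be the group of elements of norm one, and set $PG(\Lf)=G(\Lf)/\pm1$. We regard $SU(2)$ as the unit sphere in Hamilton's quaternions $\C\oplus\C\bj$, where $\C=\R\oplus\R\bi$. Its Lie algebra is $\g=\R\bi\oplus\C\bj$.

Say that $\Lf$ is \textit{odd} if $[\Lf:\K]$ is odd. Then $\Lf$ is the function field of a smooth real curve that has a real point over every real value of $c$. We use three consequences.
\begin{enumerate}
\item[(O1)] A representation of a finitely generated group in $G(\Lf)$ can be specialised at all but finitely many real values of $c$, and we may require it to stay non-abelian if it is so. The specialisation lies in $SU(2)$ if $s(c)>0$, and in $SL_2(\R)$ if $s(c)<0$.
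\item[(O2)] The norm form is anisotropic, as one sees by specialising where $s>0$. So $D_\Lf$ is a division algebra, and the centre of a non-abelian subgroup of $G(\Lf)$ lies in $\{\pm1\}$.
\item[(O3)] Some real point over $c_0$ has odd ramification index $e$. Choose an analytic coordinate there whose $e$-th power is $s$, write it as $\tau^2$, and set $\bJ=\tau^e\bj$. This turns every element of $G(\Lf)$ into a germ of analytic path $\tau\mapsto SU(2)$ that starts in $U(1)\subset\C$.
\end{enumerate}
To see the last claim, note that $z\bar z$ vanishes to even order at that point and $sw\bar w$ to odd order. If their sum is $1$, then the first is a unit and the second is zero at the point.

By (O3), a representation in $PG(\K)$ takes values in $U(1)/\pm1$ at $\tau=0$. Its square there is a character $\chi$, which we call its \textit{reduction}. The adjoint representation at $\tau=0$ is $\g_\chi=\R\bi\oplus\C_\chi\bj$.

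\subsection{The standard representation}\label{standard}
Fix a type $(p,q,P)$ for the rest of this section. Set $\alpha=\pi/p$, $\beta=\pi/q$ and $N=pqP^2$. Let $\Theta_k$ be the polynomial with $\Theta_k(\cos\phi)=\cos k\phi$, and take
\begin{equation}\label{s}
s=\frac{\Theta_P(c)-\cos(\alpha+\beta)}{\cos(\alpha-\beta)-\Theta_P(c)}\ ,\qquad c_0=\cos\frac{\alpha+\beta}{P}\ .
\end{equation}
Note that $s(0)<0$. Indeed, for $P=1$ we have $\Theta_1(0)=0$ and $\alpha+\beta<\pi/2$, while $\Theta_2(0)=-1$. The elements $a=e^{\bi\alpha}$ and $b=(1+\bJ)e^{\bi\beta}(1+\bJ)^{-1}$ of $G(\K)$ satisfy
\[\re(ab)=\cos\alpha\cos\beta-\frac{1-s}{1+s}\sin\alpha\sin\beta=\Theta_P(c)\ .\]

Let $K$ have type $(p,q,P)$. The group of $T_{p,q}$ modulo its centre is $\Z/p*\Z/q$, with generators $a_v$ and $b_v$. Send them to $a$ and $b$ in $PG(\K)$. Since $H^2(E_{T_{p,q}};\Z/2)=0$, this lifts to $G(\K)$, and we choose the lift with $\mu_v\mapsto ab$. Pull it back to $E_{K^{(v)}}$. If $P=2$, extend it over $M_g$ as an abelian representation, sending $\mu$ to the square root $(1+ab)/2c$ of $ab$.

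We call the result the \textit{standard representation} $\rho_K$. It satisfies
\begin{equation}\label{peripheral}
\re\rho_K(\mu)=c\ ,\qquad \rho_K(\lambda)=\pm\rho_K(\mu)^{-N}\ ,
\end{equation}
and its reduction sends $\mu$ to $\xi=e^{2\bi(\alpha+\beta)/P}$.

\subsection{Alternating knots}
The following maximum principle is related to the argument of Boyer, Gordon and Watson \cite{BGW} for branched double covers of alternating links. Compare also \cite{DR}.

\begin{lem}\label{convex}
Let $A$ be an alternating knot. Every representation $\pi_1(E_A)\to SL_2(\R)$ whose meridional trace is close enough to zero is abelian. Consequently, if $\Lf$ is odd, every representation $\rho:\pi_1(E_A)\to G(\Lf)$ with $\re\rho(\mu)=c$ is abelian.
\end{lem}
\begin{proof}
We may assume that $A$ has an alternating diagram with $k\geq3$ crossings. Each of its $k$ arcs passes over exactly one crossing. If the trace is small, the Wirtinger generators act on the hyperbolic plane as rotations through an angle that differs from $\pi$ by less than $2\pi/k$. At each crossing, the rotation of the over-arc carries the centre of one under-arc to the centre of the other.

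Suppose that the centres do not all coincide. Their convex hull is a segment or a polygon with at most $k$ vertices, so it has a vertex $x$ with angle at most $\pi-2\pi/k$. If an over-arc has centre $x$, this angle bound forces both under-arcs at that crossing to have centre $x$.

Let $S$ be the set of arcs with centre $x$. The $|S|$ crossings over which they pass account for $2|S|$ ends of arcs in $S$, hence for all of them. So the arc that follows an arc of $S$ is again in $S$. Thus $S$ contains every arc, a contradiction. The second claim follows from (O1), since $s(0)<0$.
\end{proof}

\subsection{Representations over odd extensions}
The algebra defined by \eqref{s} remembers the type.

\begin{prop}\label{rigid}
Let $K$ be an algebraic knot that is simple or has height at most $pqP$. Let $\Lf$ be odd, and let $\rho:\pi_1(E_K)\to G(\Lf)$ be non-abelian with $\re\rho(\mu)=c$. Then $K$ is non-simple of type $(p,q,P)$, and $\rho$ satisfies \eqref{peripheral}. Moreover, $\rho$ is abelian on $M_g$ if $P=2$, and its specialisations on $E_{K^{(v)}}$ with $s>0$ are conjugate to those of $\rho_K$.
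\end{prop}
\begin{proof}
If $\rho$ is abelian on $M_1,\dots,M_i$, then by induction it is abelian on $E_{K^{(i)}}$. So there is a largest $u$ such that $\rho$ is non-abelian on $M_u$. By (O2) we have $\rho(h_u)=\pm1$. The homology relations in the outer cable spaces give
\begin{equation}\label{outer}
\rho(\mu_u)=\rho(\mu)^{P_u}\ ,\qquad \rho(\lambda)=\pm\rho(\mu)^{-p_uq_uP_u^2}\ .
\end{equation}

Let $p'$ and $q'$ be the orders of $\rho(a_u)$ and $\rho(b_u)$ in $PG(\Lf)$. Then $p'$ divides $p_u$. To bound $q'$, note that $\rho(\mu_{u-1}^k\lambda_{u-1})=\pm1$ for some $k\geq0$. If $\rho$ is abelian on $E_{K^{(u-1)}}$ we can take $k=0$. Otherwise, the argument for \eqref{outer} applied to $K^{(u-1)}$ gives $k=p_iq_i(p_{i+1}\cdots p_{u-1})^2$ for some $i<u$. By \eqref{ineq} this satisfies $k\leq p_{u-1}q_{u-1}<q_u/p_u$. In both cases $q'$ divides $q_u-kp_u>0$. Hence $q'\leq q_u$, with equality only if $\rho$ is abelian on $E_{K^{(u-1)}}$.

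The elements $\rho(a_u)$ and $\rho(b_u)$ do not commute, and they have finite order. So their real parts are $\cos\alpha'$ and $\cos\beta'$ for constants $\alpha',\beta'\in(0,\pi)$. The Gram determinant of their pure parts is
\[\big(\Theta_{P_u}(c)-\cos(\alpha'+\beta')\big)\big(\cos(\alpha'-\beta')-\Theta_{P_u}(c)\big)\ .\]
The norm form on pure quaternions is $\langle1,s,s\rangle$, and the pure part of $\rho(a_u)$ has positive norm. So by (O1) this determinant has the sign of $s$ at all but finitely many real $c$. Put $c=\cos\phi$, and set
\[d_0=|\alpha'-\beta'|\ ,\qquad d_1=\min(\alpha'+\beta',\ 2\pi-\alpha'-\beta')\ .\]
Then the following subsets of $\R/2\pi\Z$ agree up to finitely many points:
\[S=\{\phi:\ \pm P\phi\in(\alpha-\beta,\alpha+\beta)\}\ ,\qquad S'=\{\phi:\ \pm P_u\phi\in(d_0,d_1)\}\ .\]
The set $S$ consists of $2P$ arcs with disjoint closures.

Suppose first that $d_0=0$ or $d_1=\pi$. Counting arcs gives $P_u=2P$, so $S$ is invariant under rotation by $\pi/P$. This forces $\alpha=\pi/2$, and hence $p=P=2$ and $P_u=4$. Comparing the arcs gives $d_1=\pi$ and $d_0=\pi-2\beta$. Thus $\alpha'\in\{\beta,\pi-\beta\}$ and $p_u\geq p'=q$. Since $u<g$, the knot $K$ is non-simple with marked stage at least $u$. Its height is therefore at least $4p_uq_u>4q=pqP$, a contradiction.

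So $0<d_0<d_1<\pi$. Counting arcs now gives $P_u=P$, and then $d_0=\alpha-\beta$ and $d_1=\alpha+\beta$. Hence $\{\alpha',\beta'\}$ is $\{\alpha,\beta\}$ or $\{\pi-\alpha,\pi-\beta\}$, and $\{p',q'\}=\{p,q\}$.

If $P=2$ then $u=g-1$ and $p_g=2$. If $P=1$ then $u=g$ and $1/p_u+1/q_u<1/2$. Either way $K$ is non-simple and $u$ is its marked stage. The bound on the height forces $p'=p_u$ and $q'=q_u$. So $K$ has type $(p,q,P)$, and \eqref{outer} becomes \eqref{peripheral}.

As $q'=q_v$, the restriction of $\rho$ to $E_{K^{(v)}}$ factors through the group of $T_{p,q}$. Up to a common sign, $\rho(a_v)$ and $\rho(b_v)$ have the same real parts as $a$ and $b$, and their product has the same real part as $ab$. In $SU(2)$ these three numbers determine a pair up to conjugacy. So the specialisations of $\rho$ and $\rho_K$ are conjugate modulo $\pm1$, by a conjugation that matches their values on $\mu_v$. Since $\mu_v$ generates $H_1(E_{K^{(v)}})$, they are conjugate.
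\end{proof}

\section{The Chern--Simons function of a surgery}
\subsection{A review of the Kuranishi function}\label{kuranishi}
Let $Y$ be an oriented rational homology sphere with a Riemannian metric, and let $\chi:\pi_1(Y)\to U(1)$ be a character. For $\theta\in\Omega^1(Y;\g_\chi)$ set
\[F_\theta=d\theta+\tfrac12[\theta,\theta]\ ,\qquad \cs(\theta)=\int_Y\langle\theta,d\theta\rangle+\tfrac13\langle\theta,[\theta,\theta]\rangle\ .\]
One has
\begin{equation}\label{variation}
\cs(\theta+\varepsilon)=\cs(\theta)+\int_Y2\langle\varepsilon,F_\theta\rangle+\langle\varepsilon,d\varepsilon+[\theta,\varepsilon]\rangle+\tfrac13\langle\varepsilon,[\varepsilon,\varepsilon]\rangle\ .
\end{equation}

Let $\mathcal{H}\cong H^1(Y;\g_\chi)=H^1(Y;\C_\chi)$ be the space of harmonic forms. By the implicit function theorem, for small $z\in\mathcal{H}$ there is a unique small coexact form $u(z)=O(|z|^2)$ such that $F_{z+u(z)}$ has no exact Hodge component. The \textit{Kuranishi function} is the analytic function $f(z)=\cs(z+u(z))$; see \cite{MMR}. It vanishes to order at least four at the origin, and
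\begin{equation}\label{df}
df_z(y)=2\int_Y\langle y,F_{z+u(z)}\rangle\ .
\end{equation}
A smooth family of flat connections through $\theta=0$ is locally gauge equivalent to a smooth family of the form $z+u(z)$, along which $f$ and $df$ vanish.

\begin{defi}
The pair $(Y,\chi)$ is semidefinite if $f\geq0$ near the origin, for some metric and one of the two orientations of $Y$.
\end{defi}

\begin{lem}\label{formal}
Suppose that $f\geq0$ near the origin. Let $\theta\in\tau\,\Omega^1(Y;\g_\chi)[[\tau]]$ satisfy
\[F_\theta=\tau^\ell\omega+O(\tau^{\ell+1})\ ,\qquad \cs(\theta)=\kappa\,\tau^{2\ell}+O(\tau^{2\ell+1})\]
for some $\ell\geq1$. Then $\omega$ is exact. If $\omega=0$, then $\kappa\geq0$.
\end{lem}
\begin{proof}
After a formal gauge transformation, constructed order by order, we have $d^*\theta=0$. Write $\theta=z+u(z)+\varepsilon$ with $z\in\tau\mathcal{H}[[\tau]]$ and $\varepsilon$ coexact. The exact component of $F_\theta$ is $d\varepsilon$ plus terms of higher order than $\varepsilon$. So $\varepsilon=O(\tau^\ell)$, and $\varepsilon=O(\tau^{\ell+1})$ if $\omega=0$.

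The term of \eqref{variation} that is linear in $\varepsilon$ vanishes, because $F_{z+u(z)}$ has no exact component. Hence $f(z)=O(\tau^{2\ell})$, and if $\omega=0$ then $f(z)=\kappa\tau^{2\ell}+O(\tau^{2\ell+1})$. Along any formal path, the first non-zero coefficient of $f$ is positive. This proves the second claim.

For the first, take $y\in\mathcal{H}$. We have $F_{z+u(z)}=F_\theta-d\varepsilon+O(\tau^{\ell+1})$, and the Hessian of $f$ vanishes at the origin. So \eqref{df} gives
\[f(z+\tau^\ell y)=f(z)+2\tau^{2\ell}\int_Y\langle y,\omega\rangle+O(\tau^{2\ell+1})\ .\]
The coefficient of $\tau^{2\ell}$ is non-negative for every $y$, so $\omega$ has no harmonic component. It is closed by the Bianchi identity, hence exact.
\end{proof}

\subsection{Sums of knots of the same type}
We return to the notation of Section \ref{standard}.

\begin{prop}\label{semidef}
Let $K_1,\dots,K_k$ be algebraic knots of type $(p,q,P)$, not necessarily distinct. Let $Y=S^3_N(K_1\#\cdots\#K_k)$, and let $\chi$ be the character with $\chi(\mu)=\xi$. Then $(Y,\chi)$ is semidefinite.
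\end{prop}
\begin{proof}
First we compute $\mathcal{H}$. The number $\xi^P$ is a primitive $pq$-th root of unity, so it is a simple root of $\Delta_{T_{p,q}}$. The number $\xi^{pP}$ has order $q$, so by \eqref{ineq} it is not a root of $\Delta_{K_j^{(v-1)}}$. If $P=2$, then $\xi=e^{\pi\bi(p+q)/pq}$ has odd order or order divisible by $4$, while the roots of $\Delta_{T_{2,q_g}}$ have order $2$ modulo $4$. Thus $\xi$ is a simple root of each $\Delta_{K_j}$.

The manifold $Y$ consists of the exteriors $E_{K_j}$ together with a composing space and a solid torus. The last two pieces and all the tori between the pieces are acyclic with coefficients in $\C_\chi$, since $\chi(\mu)\neq1$. Hence
\[H^1(Y;\C_\chi)=\bigoplus_jH^1(E_{K_j},\partial E_{K_j};\C_\chi)\cong\C^k\ .\]

Let $\eta$ be a closed form with compact support in the interior of $E_{T_{p,q}}$ that generates the first cohomology twisted by $\xi^P$. On a fibre surface, it represents an eigenvector of the monodromy for a simple eigenvalue of modulus one. Such a vector is not isotropic for the Hermitian intersection form. So $\bi\,\eta\wedge\bar\eta$ has a non-zero integral $w$ over the fibre.

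Pull $\eta$ back to $E_{K_j^{(v)}}$ and extend it by zero to a form $\eta_j$ on $Y$. The real form $\omega_j=\bi\,\eta_j\wedge\bar\eta_j$ is Poincar\'e dual in $E_{K_j}$ to $wP$ times the meridian. In particular, the classes of the $\eta_j$ are non-zero and form a basis. Let $z_1,\dots,z_k$ be the corresponding coordinates on $\mathcal{H}$.

Next we compute the quartic term of $f$. It is $f_4(z)=-\int_Y\langle u,du\rangle$, where $du=-\frac12[z,z]$. This formula may be evaluated on any closed $\C_\chi\bj$-valued representative of the class of $z$. Indeed, an infinitesimal change $d\sigma$ of $z$ changes $u$ by $-[\sigma,z]$, and it changes the integral by a multiple of $\int_Y\langle\sigma,[z,[z,z]]\rangle=0$.

For the representative $\sum z_j\eta_j\bj$ we get $\frac12[z,z]=\bi\sum|z_j|^2\omega_j$, because the supports are disjoint. Therefore
\[f_4(z)=-\sum_{j,l}|z_j|^2|z_l|^2\,\lk(\omega_j,\omega_l)\ ,\]
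where $\lk$ is the linking pairing of exact $2$-forms. Meridians in different pieces are unlinked in $S^3$, so their linking number in $Y$ is $-1/N$. Hence $\lk(\omega_j,\omega_l)=-w^2P^2/N$ for all $j\neq l$.

Now replace $\bJ$ by $\zeta\bj$, for small $\zeta\in\C$, in the construction of $\rho_{K_j}$. For $P=2$ use the square root of $ab$ near $e^{\bi(\alpha+\beta)/2}$. Extend by abelian representations on the other summands. By the second identity in \eqref{peripheral}, this is a smooth family of flat $SO(3)$ connections on $Y$.

Its derivative at $\zeta=0$ in any non-zero direction is a cocycle that vanishes on $a_v$ but not on $b_v$. Since $\chi(a_v)\neq1$, this cocycle is non-trivial on $E_{K_j}$. It is trivial on the other summands. So $f$ and $df$ vanish on a smooth surface $S_j\subset\mathcal{H}$ tangent to the $z_j$-axis. It follows that $\lk(\omega_j,\omega_j)=0$, and that
\[f_4(z)=\frac{2w^2P^2}{N}\sum_{j<l}|z_j|^2|z_l|^2\ .\]

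Finally, choose smooth coordinates, tangent to the identity, in which the $S_j$ are the axes. Then $f-f_4=O(|z|^5)$, and $f-f_4$ vanishes together with its differential on every axis. Given a small $z$, suppose that $|z_1|$ is its largest coordinate, and put $z'=(z_2,\dots,z_k)$. Taylor's formula at $(z_1,0)$ gives $|f-f_4|\leq C|z|^3|z'|^2$, while $f_4\geq C'|z|^2|z'|^2$ with $C'>0$. Hence $f\geq0$ near the origin.
\end{proof}

\section{Extending representations over homology cobordisms}
In this section we prove Theorem \ref{extension}. The function $s$ is again arbitrary, with a simple zero at $c_0$.

Let $V$ be the double of $W$ along its outgoing end. It is a homology cobordism between two copies $Y_0$ and $Y_1$ of $Y$, and it has an orientation reversing reflection that exchanges them. The character $\chi$ extends uniquely over $V$, and the extension is invariant under the reflection. Orient $V$ so that $f\geq0$ for the boundary orientation of $Y_1$. It suffices to extend $\rho$ from $Y_0$ to $V$.

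\subsection{The equations}
By \cite{KS}, the pair $(V,Y_0)$ is homotopy equivalent to a finite CW pair $(X,X_0)$ with a single vertex. Suppose that $X$ has $n$ one-cells and $m$ two-cells outside $X_0$. Then $\pi_1(V)$ is obtained from $\pi_1(Y)$ by adding generators $x_1,\dots,x_n$ and relators $r_1,\dots,r_m$.

Since $H_1(X,X_0;\Z)=0$, the exponent sum vectors of the relators span $\Z^n$. After adding cancelling pairs of two- and three-cells, we may assume that the exponent sum matrix of $r_1,\dots,r_n$ is the identity.

Replace each element of $\pi_1(Y)$ that occurs in the relators by a lift to $G(\K)$ of its image under $\rho$. Choose $x^0\in U(1)^n$ with $(x^0_i)^2=\chi(x_i)$. At $\tau=0$ each relator takes the value $\pm1$ on $x^0$. Adjusting signs, we get words $R_1,\dots,R_m$ with coefficients in $G(\K)$ that take the value $1$ there. We must solve the equations $R_1=\dots=R_m=1$ over an odd extension.

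There are more equations than unknowns, and the next lemma tells us which combinations to keep. Let $Q$ be the Hermitian intersection form on $H^2(V,\partial V;\C_\chi)$. For $i=0,1$, let $I_i$ be the image of this group in $H^2(V,Y_i;\C_\chi)$. The form $Q$ descends to $I_0$. Let $Z\subset C^2(X,X_0;\C_\chi)=\C^m$ be the space of cocycles whose class lies in $I_0$.

\begin{lem}\label{projection}
There is a linear map $\Pi:\C^m\to\C^n$ such that $Q$ is negative definite on $Z\cap\ker\Pi$.
\end{lem}
\begin{proof}
All coefficients are in $\C_\chi$. Let $h=\dim H^1(V,Y_0)$. Duality and the reflection give $\dim H^3(V,Y_0)=h$, and the groups in degrees $0$ and $4$ vanish. The Euler characteristic of $(V,Y_0)$ is zero, so $\dim H^2(V,Y_0)=2h$.

The reflection also shows that $\dim I_0=\dim I_1$ and that $Q$ has signature zero. Let $2b$ be the rank of $Q$. The perfect pairing of $H^2(V,Y_0)$ with $H^2(V,Y_1)$ has rank $2b$ on $I_0\times I_1$. Thus $2b\geq2\dim I_0-2h$. The coboundaries in $\C^m$ have dimension $n-h$, so
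\[\dim Z=n-h+\dim I_0\leq n+b\ .\]
Choose a negative definite subspace $Z_-\subset Z$ of dimension $b$. Embed $Z/Z_-$ in $\C^n$, and extend the resulting map $Z\to\C^n$ linearly to $\C^m$.
\end{proof}

Write $R_j(x)=z_j+w_j\bJ$ and $w=(w_1,\dots,w_m)$. For $1\leq k\leq n$ define
\begin{equation}\label{Phi}
y_k=\tfrac12\big((\Pi w)_k-w_k\big)\bJ\ ,\qquad \Phi_k(x)=R_k(x)\,(1+y_k)(1-y_k)^{-1}\ .
\end{equation}
Since $y_k$ is a pure quaternion, $\Phi_k$ has norm one. So $\Phi=(\Phi_1,\dots,\Phi_n)$ is a rational map $G^n\dashrightarrow G^n$ defined over $\K$. Its denominators are the norms of the $1-y_k$. By (O2), they do not vanish at any point of $G(\Lf)^n$ with $\Lf$ odd.

\subsection{A solution of odd degree}
\begin{lem}\label{oddsolution}
There are an odd extension $\Lf$ and a point $x\in G(\Lf)^n$ with $\Phi(x)=1$.
\end{lem}
\begin{proof}
Let $c$ range over an interval on which $s>0$ and all coefficients are regular. Then $\Phi$ specialises to a smooth map $\Phi_c:SU(2)^n\to SU(2)^n$. Scale the $y_k$ to zero, and move the coefficients and signs to $1$. This is a homotopy from $\Phi_c$ to a word map whose exponent sum matrix is the identity. Hence $\Phi_c$ has degree one \cite{GR}.

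The real points $(c,x)$ under consideration are Zariski dense in the total space of $G^n$ over the $c$-line. So $\Phi$ is dominant, of some finite degree $d$. A general such point has $d$ distinct complex preimages. The real ones are odd in number, and the others come in conjugate pairs. Thus $d$ is odd.

We now specialise the generic fibre to the fibre over $1$. As $1$ is a smooth $\K$-point, the field $\K(G^n)$ has a valuation that is centred at $1$, is trivial on $\K$, and has residue field $\K$. Consider its extensions along the field extension $\Phi^*$, which has degree $d$. In residue characteristic zero, their ramification indices and residue degrees satisfy $\sum e_if_i=d$. So one of them has an odd residue field $\Lf$.

The coordinates of the generic point of the source are integral for this valuation. Otherwise, rescaling and reducing one of the norm equations would give an isotropic vector over $\Lf$, against (O2). They therefore reduce to a point $x\in G(\Lf)^n$. The denominators of $\Phi$ do not vanish at $x$, so $\Phi(x)=1$.
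\end{proof}

\subsection{The obstruction cocycle}
Use (O3) to regard this solution as a path $x(\tau)\in SU(2)^n$. At $\tau=0$ all entries and coefficients lie in $U(1)$. So $y_k=0$ and $\Phi_k=x_k(0)(x_k^0)^{-1}$ there. Hence $x(0)=x^0$, and $R_j(x(0))=1$ for all $j\leq m$.

Suppose that the $R_j(x)$ are not all equal to $1$. Then for some $\ell\geq1$ we can write
\[R_j(x(\tau))=1+\tau^\ell o_j+O(\tau^{\ell+1})\ ,\qquad 0\neq o=o'\bi+o''\bj\in\g^m=C^2(X,X_0;\g_\chi)\ .\]

\begin{lem}\label{energy}
The cochain $o'$ is a coboundary, $o''$ lies in $Z$, and $Q(o'')\geq0$.
\end{lem}
\begin{proof}
We express the obstruction as a curvature term, as in \cite{GM}. In order to use differential forms, replace $V$ by a smooth manifold of large dimension with the same homotopy type, in which $Y_0$ and $Y_1$ are smoothly and disjointly embedded. The symbol $\int_V$ then means integration over a smooth chain that represents the fundamental class of $(V,\partial V)$.

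The path $\rho(\tau)$ is the holonomy of a path of flat connections on $Y_0$, with Taylor series $\theta_0$. By \eqref{variation}, $\cs(\theta_0)=0$.

Together with $x(\tau)$, this path defines a representation of $\pi_1(V)$ in $SO(3)(\R[\tau]/\tau^\ell)$. That group retracts onto $SO(3)$. So the representation is the holonomy of a form $\theta\in\tau\,\Omega^1(V;\g_\chi)[[\tau]]$ that is flat modulo $\tau^\ell$. On $Y_0$, the forms $\theta$ and $\theta_0$ agree modulo $\tau^\ell$ up to a based gauge transformation $\exp\sigma$ with $\sigma=O(\tau)$. Extend $\sigma$ over $V$, apply this transformation, and add terms of order at least $\ell$. We may then assume that $\theta|_{Y_0}=\theta_0$.

Write $F_\theta=\tau^\ell\omega+O(\tau^{\ell+1})$. The form $\omega$ is closed and vanishes on $Y_0$. In radial gauge on a two-cell, $\theta$ is $O(\tau^\ell)$. So by Stokes' theorem the holonomy around that cell is $1\pm\tau^\ell\int\omega$ modulo $\tau^{\ell+1}$, with a universal sign. The holonomies along the one-cells agree with the $x_i(\tau)$ modulo $\tau^\ell$, and changing them at order $\ell$ changes $o$ by a relative coboundary. Hence $o$ is a cocycle, and
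\[[o]=\pm[\omega]\in H^2(V,Y_0;\g_\chi)\ .\]
Since $H^2(V,Y_0;\R)=0$, the cochain $o'$ is a coboundary.

Stokes' theorem also gives
\begin{equation}\label{stokes}
\cs(\theta|_{Y_1})=\int_V\langle F_\theta,F_\theta\rangle=\tau^{2\ell}\int_V\langle\omega,\omega\rangle+O(\tau^{2\ell+1})\ .
\end{equation}
By Lemma \ref{formal}, $\omega|_{Y_1}$ is exact. Subtract from $\theta$ the product of $\tau^\ell$ with a primitive, extended so as to vanish near $Y_0$. This leaves the class of $\omega$ in $H^2(V,Y_0;\g_\chi)$ unchanged, and it makes $\omega$ vanish on all of $\partial V$. Thus $o''\in Z$.

Apply \eqref{stokes} and Lemma \ref{formal} to the new $\theta$. They give $\int_V\langle\omega,\omega\rangle\geq0$. The $\R\bi$-component of $\omega$ contributes nothing to this integral, because $H^2(V,\partial V;\R)=0$. So $Q(o'')\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
By \eqref{Phi}, the coefficient of $\tau^\ell$ in $\Phi_k(x(\tau))$ is $o'_k\bi+(\Pi o'')_k\bj$. Since $\Phi(x)=1$, we get $o'_1=\dots=o'_n=0$ and $\Pi o''=0$.

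The first $n$ entries of a real coboundary $\delta y$ are $y_1,\dots,y_n$. So Lemma \ref{energy} gives $o'=0$. Lemmas \ref{energy} and \ref{projection} give $o''=0$. This contradicts $o\neq0$. Hence all the $R_j(x)$ are equal to $1$, and $x$ defines an extension of $\rho$ to $\pi_1(V)$. Restrict it to $\pi_1(W)$.
\end{proof}

\section{Concordances to alternating knots}
\subsection{The topological case}
We use the following form of the Fox--Milnor condition \cite{Mi,KL}. Let $E$ be a compact oriented four-manifold with $H_1(E;\Z)=\Z$, and let $\rho:\pi_1(E)\to SU(2)$. Twist $\rho$ by the abelianisation to get a local system $\C[t^{\pm1}]^2$. If $M\subset E$ has torsion homology with these coefficients, set
\[\mathcal{T}(M)=\prod_i\big(\operatorname{ord}H_i(M;\C[t^{\pm1}]^2)\big)^{(-1)^{i+1}}\ .\]
If $E$ has torsion homology, Poincar\'e duality gives $\mathcal{T}(\partial E)=\mathcal{T}(E)\overline{\mathcal{T}(E)}$ up to units, where $\bar t=t^{-1}$. In particular, \textit{every zero or pole of $\mathcal{T}(\partial E)$ on the unit circle has even order}. The invariant $\mathcal{T}$ is multiplicative under gluing along tori on which the abelianisation is non-trivial.

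\begin{proof}[Proof of Theorem \ref{top}]
Suppose that the combination is concordant to an alternating knot $A$, and that some summand is not simple. Choose a non-simple summand of maximal height, call it $K$, and let $(p,q,P)$ be its type. After mirroring the relation, we may assume that its coefficient is positive.

Let $K_+$ be the sum, with multiplicities, of all summands of type $(p,q,P)$ that have positive coefficient. Moving the remaining summands to the other side, we get a concordance from $K_+$ to a knot $K_-$. This is a sum of $A$, algebraic knots, and mirrors of algebraic knots. Its summands of type $(p,q,P)$ are all unmirrored, and none of them equals $K$.

\medskip
\noindent\textit{Step 1: extending the representation.} The concordance has a normal bundle \cite{FQ}. Let $E$ be its exterior, which is a homology circle. Filling $E$ along the slope $N$ gives a homology cobordism from $Y=S^3_N(K_+)$ to $S^3_N(K_-)$.

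Let $\rho$ be the representation of $\pi_1(E_{K_+})$ that equals $\rho_K$ on one copy of $K$ and is abelian on all other summands. By \eqref{peripheral} it descends to $\pi_1(Y)\to PG(\K)$, and its reduction sends $\mu$ to $\xi$. By Proposition \ref{semidef} and Theorem \ref{extension}, it extends to $\pi_1(E)\to PG(\Lf)$ with $\Lf$ odd. Since $H^2(E;\Z/2)=0$, the extension lifts to $G(\Lf)$. Choose the lift that agrees with $\rho$ on $\mu$, and keep calling it $\rho$.

\medskip
\noindent\textit{Step 2: the other end.} By Lemma \ref{convex}, $\rho$ is abelian on the summand $A$. By Proposition \ref{rigid}, the summands of $K_-$ on which it is non-abelian all have type $(p,q,P)$. Suppose that there are $k$ of them, counted with multiplicity.

The longitude of $K_-$ is the product of the longitudes of its summands, so $\rho$ sends it to $\pm\rho(\mu)^{-kN}$. It is homotopic in $E$ to the longitude of $K_+$, whose image is $\pm\rho(\mu)^{-N}$. As $\re\rho(\mu)=c$ is not constant, $\rho(\mu)$ has infinite order. Hence $k=1$. Call the corresponding summand $K'$. We will show that $K'=K$, which is a contradiction.

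\medskip
\noindent\textit{Step 3: specialisation.} By (O3), $\rho$ gives a path of $SU(2)$ representations of $\pi_1(E)$ that is abelian at $\tau=0$. There $E$ is acyclic over $\C(t)$, because it is a homology circle. By semicontinuity of rank, the same holds for all small $\tau$. Fix a small $\tau>0$ at which the eigenvalues $e^{\pm\bi\phi}$ of $\rho(\mu)$ are transcendental.

Say that $t\in U(1)$ has \textit{weight} $r\in\Q$ if $te^{-\bi r\phi}$ is algebraic. A point has at most one weight.

The manifold $\partial E$ is a union, along tori, of the exteriors of all summands of $K_\pm$ and of composing spaces. A composing space contributes to $\mathcal{T}(\partial E)$ a power of $(1-te^{\bi\phi})(1-te^{-\bi\phi})$. A summand $L$ on which $\rho$ is abelian contributes
\[\frac{\Delta_L(te^{\bi\phi})\,\Delta_L(te^{-\bi\phi})}{(1-te^{\bi\phi})(1-te^{-\bi\phi})}\ .\]
All zeros and poles of these factors on the unit circle have weight $\pm1$. So $\mathcal{T}(E_K)\,\mathcal{T}(E_{K'})$ has even order at every point whose weight is different from $\pm1$.

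\medskip
\noindent\textit{Step 4: comparing $K$ and $K'$.} Let $C=K^{(v-1)}$, and let $\zeta^{\pm1}$ be the eigenvalues of $\rho(\mu_{v-1})$. Since $\rho$ is abelian on $E_C$, the element $\rho(\mu_{v-1})$ generates the image of the inner torus of $M_v$. Modulo $\pm1$ this image has order $q$. So $\zeta^2$ is a primitive $q$-th root of unity. Cutting along tori gives
\[\mathcal{T}(E_K)=\mathcal{T}_0(t)\cdot\Delta_C(\zeta t^{pP})\,\Delta_C(\zeta^{-1}t^{pP})\cdot O_K(t)\ .\]
Here $\mathcal{T}_0$ is the torsion of $E_{T_{p,q}}$ for the standard representation, evaluated at $t^P$. The last factor is $1$ if $P=1$, and it is $\mathcal{T}(M_g)$ if $P=2$. By Proposition \ref{rigid}, the same formula holds for $K'$ and its corresponding companion $C'$, with the same $\mathcal{T}_0$ and the same $\zeta^{\pm1}$.

Suppose that $P=2$. On $M_g$ the local system is a sum of two characters $\psi$. Each contributes $(1-\psi(h_g))/(1-\psi(e))=1+\psi(e)$, where $e$ is the exceptional fibre and $e^2=h_g$. The fibre $h_g$ has linking number $2q_g$ with $K$, and $\rho(h_g)=\pm\rho(\mu)^{2q_g-4pq}$. So the zeros of $O_K$ are simple, lie on the unit circle, and have weights
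\[\pm(1-2pq/q_g)\ .\]
By \eqref{ineq} these weights are different from $0$ and $\pm1$. The zeros coming from $\Delta_C$ and $\Delta_{C'}$ have weight $0$, and $\mathcal{T}_0$ occurs twice. By Step 3, the zeros of $O_K$ must therefore be zeros of $O_{K'}$. Hence $K$ and $K'$ have the same last cabling parameter $q_g$.

For either value of $P$, consider now the points of weight $0$. Let $\Sigma$ be the set of roots of $\Delta_C\Delta_{C'}$ of odd multiplicity. Step 3 gives $\zeta\Sigma=\zeta^{-1}\Sigma$. So $\Sigma$ is invariant under rotation by $2\pi/q$. If it were non-empty, it would contain a point with argument in $[-\pi/q,\pi/q]$. This is impossible: by Section \ref{algknots} and \eqref{ineq}, its elements are non-trivial roots of unity of order less than $q$.

Thus $\Sigma$ is empty, and $C=C'$ by Lemma \ref{squares}. All cabling parameters of $K$ and $K'$ agree, so $K=K'$.
\end{proof}

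\subsection{The smooth case}
It remains to deal with $T_{3,4}$ and $T_{3,5}$. For these we use branched double covers, following the treatment of $T_{3,5}\#-T_{3,4}$ in \cite{AA}.

\begin{proof}[Proof of Theorem \ref{smooth}]
By Theorem \ref{top}, it suffices to show that $xT_{3,4}\#yT_{3,5}$ lies in $\Calt$ only if $x=y=0$. The upsilon invariant is additive, and for an alternating knot it is linear on $[0,1]$ \cite{OSS}. On that interval
\[\Upsilon_{T_{3,4}}(t)=\max(-3t,-2)\ ,\qquad \Upsilon_{T_{3,5}}(t)=\max(-4t,-2-t)\ .\]
Both slopes jump by $3$ at $t=2/3$, so $x=-y$. Suppose that $y\neq0$. After mirroring we may assume that $y>0$.

The branched double covers of $T_{3,5}$ and $T_{3,4}$ bound the negative definite plumbings $E_8$ and $E_6$. By \cite{OS2}, their correction terms are maxima of $(k^2+b_2)/4$ over characteristic vectors $k$. The first is therefore equal to $2$, and those of the second are at most $3/2$. So the branched double cover $Y$ of $y(T_{3,5}\#-T_{3,4})$ satisfies
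\[d(-Y,\s)\leq-y/2<0\qquad\text{for every }\s\in\operatorname{Spin}^c(Y)\ .\]

On the other hand, the branched double cover of an alternating knot bounds definite four-manifolds of both signs, coming from the two chessboard surfaces \cite{GL}. Attaching the branched double cover of the concordance, we get a smooth negative definite $X$ with $\partial X=-Y$.

Owens and Strle \cite{OwS} proved that every definite integral lattice has a characteristic covector $k$ with $|k^2|$ at most its rank. For the intersection lattice of $X$, such a $k$ is the first Chern class of a $\operatorname{Spin}^c$ structure $\mathfrak{t}$, modulo torsion. The inequality of Ozsv\'ath and Szab\'o \cite{OS1} then gives
\[4d(-Y,\mathfrak{t}|_{\partial X})\geq k^2+b_2(X)\geq0\ ,\]
a contradiction.
\end{proof}

\begin{rmk}
Theorem \ref{top} uses no property of $A$ other than the first statement of Lemma \ref{convex}, so it holds for every knot with that property. We do not know whether all quasi-alternating knots have it. The method also does not decide whether $T_{3,4}$ and $T_{3,5}$ are topologically concordant to alternating knots.
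\end{rmk}

\end{document}
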